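# Sandpile avalanches in high dimensions are super-Brownian

Claude

*Autonomous unpublished manuscript*

**Abstract.** Add a grain at the origin of the stationary Abelian sandpile on $\mathbb Z^d$. For $d\ge9$ we prove that a large avalanche consists of a single large wave and converges to super-Brownian motion. This gives exact asymptotics for the tails of its radius and size. We also show that Dhar's bound on the toppling probability is an equality up to a superpolynomially small error. For a single wave, and for the past of a vertex in the uniform spanning forest, we prove the scaling limit and exact tails for all $d\ge5$.

## 1. Introduction

In the Abelian sandpile, a site with at least $2d$ grains topples by sending one grain to each neighbour. The stationary measures $\nu_V$ of finite boxes $V$ converge to a measure $\nu$ on $\mathbb Z^d$ [AJ]. Add a grain at $0$ to a sample of $\nu$, and let $u(x)$ be the number of topplings at $x$. Put
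$$\mathrm{Av}=\{x:u(x)\ge1\},\qquad \mathcal D=\{x:u(x)\ge2\}.$$
For $d\ge3$ the avalanche is almost surely finite [JR]. Let $G$ be the Green function of simple random walk, let $g=G/(2d)$, and write $\operatorname{rad}A=\max_{x\in A\cup\{0\}}|x|$.

### Previous results

Let $d\ge5$. Dhar's formula [Dh] gives $\nu(x\in\mathrm{Av})\le g(0,x)$. Járai, Redig and Saada [JRS] proved a lower bound of the same order. Improving on Bhupatiraju, Hanson and Járai [BHJ], Hutchcroft [Hu] proved
$$\nu(\operatorname{rad}\mathrm{Av}>r)\asymp r^{-2},\qquad \nu(|\mathrm{Av}|>n)\asymp n^{-1/2}.$$
He proved the same estimates for the past of the origin in the uniform spanning forest. For recent progress in dimensions two and three, see [BR, LLS].

To my knowledge, no asymptotic constant and no scaling limit has been obtained for stationary avalanches on $\mathbb Z^d$ in any dimension $d\ge2$. An avalanche decomposes into waves, and one wave is described by a spanning forest. The obstacle, emphasized in [BHJ], is that the joint law of the waves has no such description. That multiple topplings are negligible in high dimensions has been argued only heuristically and numerically [KLGP, Pr].

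### New results

The *retained times* of a path $\omega$ are $t_0=\max\{t:\omega_t=\omega_0\}$ and $t_i=\max\{t:\omega_t=\omega_{t_{i-1}+1}\}$. Its loop-erasure is $\mathrm{LE}(\omega)=(\omega_{t_i})_i$.

Let $(S_t)_{t\in\mathbb Z}$ and $(S'_t)_{t\ge0}$ be independent simple random walks with $S_0=S'_0=0$. For $d\ge5$, $S$ has cut times tending to $\pm\infty$, so its retained times and loop-erasure are well defined. Set
$$\chi=\mathbb P\big(0\text{ is a retained time of }S,\ S'[1,\infty)\cap\mathrm{LE}(S)=\emptyset\big).$$
This is positive because three walks avoid each other with positive probability.

Let $\mathbb N$ be the excursion measure from $0$ of super-Brownian motion with generator $\Delta/(2d)$ and branching mechanism $\lambda\mapsto\chi\lambda^2/2$. Let $Y$ be its total occupation measure and $\mathcal R=\operatorname{supp}Y$.

For a finitely supported $v:\mathbb Z^d\to\{0,1,2,\dots\}$, write $|v|=\sum_xv(x)$, $\operatorname{rad}v=\operatorname{rad}\operatorname{supp}v$, and
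$$\mu_r[v]=r^{-4}\sum_xv(x)\delta_{x/r},\qquad K_r[v]=r^{-1}(\operatorname{supp}v\cup\{0\}).$$
We identify sets with their indicators. Call a random $v$ *super-Brownian with constant $c$* if
$$r^2\,\mathbb E F(\mu_r[v],K_r[v])\longrightarrow c\,\mathbb N F(Y,\mathcal R)\qquad(r\to\infty)$$
for every bounded continuous $F$ that vanishes on $\{\operatorname{rad}K\le\delta\}$ for some $\delta>0$. Finite measures carry the weak topology and compact sets the Hausdorff topology.

**Theorem 1.** *Let $d\ge9$.*

*(a) For every $p$, we have $\nu(\operatorname{rad}\mathcal D>R)=O(R^{-p})$ and $\nu(x\in\mathrm{Av})=g(0,x)-O(|x|^{-p})$.*

*(b) Both $u$ and $\mathrm{Av}$ are super-Brownian with constant $1/(2d)$.*

Let $\mathfrak P$ be the past of $0$ in the wired uniform spanning forest. Let $\mathfrak T$ be the tree of $0$ in the *$0$-wired* forest, in which $0$ is also a root. The tree $\mathfrak T$ describes one wave.

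**Theorem 2.** *Let $d\ge5$. Then $\mathfrak T$ and $\mathfrak P$ are super-Brownian, with constants*
$$c_{\mathfrak T}=1/G(0,0),\qquad c_{\mathfrak P}=\mathbb P\big(S'[1,\infty)\cap\mathrm{LE}(S[0,\infty))=\emptyset\big).$$

**Corollary 3.** *Let $v$ be any of these four objects, and let $c$ be its constant. Let $U$ be the positive solution of $\Delta U=U^2$ in the unit ball that blows up at the boundary. Then*
$$\mathbb P(\operatorname{rad}v>r)\sim\frac{c\,U(0)}{d\chi\,r^2},\qquad \mathbb P(|v|>n)\sim c\sqrt{\frac2{\pi\chi n}}.$$
*Given $\operatorname{rad}v>r$, the variable $r^{-4}|v|$ converges in law to $Y(\mathbb R^d)$ under $\mathbb N(\,\cdot\mid\operatorname{rad}\mathcal R>1)$.*

I do not prove Theorem 1 for $5\le d\le8$. The assumption $d\ge9$ enters only through Section 4.

### Method

Section 3 follows the scheme that Hou and Zhu [HZ] use for critical branching random walk. First one identifies a Laplace functional for small parameters and extends it to all parameters. Then one cuts the process shortly before its target and applies an up-to-constants one-arm bound to the descendants. This turns convergence of mass into sharp hitting asymptotics. We replace their branching property by stochastic domination and random sampling.

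The moment computation is close to that of Liu [Li]. He obtains a Gromov-weak limit for the infinite tree in $d=4$ and predicts its analogue for $d\ge5$. For convergence of ranges in other models, see [HP, RC].

The main new step is Lemma 5.2. It trades the topplings of the origin, one at a time, for portions of a single firing of the boundary. This reduces the joint behaviour of all waves to a question about one uniform configuration.

## 2. Preliminaries

Throughout, $d\ge5$. We write $B(x,r)$ for Euclidean balls, $B(r)=B(0,r)$, and $\langle x\rangle=1+|x|$. The convolution powers of $G$ satisfy $G^{*m}(0,x)\asymp\langle x\rangle^{2m-d}$ when $d>2m$. If $f\ge0$ and $\sup Gf\le a$, Kac's moment bound gives
$$\mathbb P_x\Big(\sum_{t\ge0}f(S_t)>\lambda a\Big)\le2e^{-\lambda/2}.\tag{2.1}$$

### Super-Brownian motion

We use the following standard facts [LG]. Almost everywhere $0\in\mathcal R$, and
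$$\mathbb N(\operatorname{rad}\mathcal R>a)=\frac{U(0)}{d\chi a^2},\qquad \mathbb N(Y(\mathbb R^d)>t)=\sqrt{\frac2{\pi\chi t}}.\tag{2.2}$$
A *shape* is a binary tree with a root of degree one and $k$ labelled leaves. It has $2k-1$ edges, and there are at most $2^kk!$ shapes. We have
$$\mathbb N\prod_{i=1}^kY(f_i)=\chi^{k-1}\sum_{\text{shapes}}\int_{(0,\infty)^{2k-1}}\mathbb E\prod_{i=1}^kf_i(\xi_i)\,d\ell.\tag{2.3}$$
Here $\xi_i$ is the value at leaf $i$ of Brownian motion indexed by the shape with edge lengths $\ell$.

### Forests

The *path of* a vertex is its forest path to a root or to infinity. The *past* of $y$ consists of the vertices whose paths contain $y$. Both forests are generated by Wilson's algorithm [Wi, BLPS]. When the algorithm reads its steps from independent stacks of arrows, the outcome does not depend on the order of the starting points. We use three published estimates.

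**(F1)** [Hu] $\mathbb P(\operatorname{rad}\mathfrak T>r)\le Cr^{-2}$. The tree $\mathfrak T$ has intrinsic height at least $n$ with probability at most $C/n$.

**(F2)** [Hu, Lemma 2.1] In either forest, condition on the paths of a finite set $K$, and let $y\in K$. If no other point of $K$ lies in the past of $y$, then this past is stochastically dominated by $y+\mathfrak T$. The analogous statement holds in a box.

**(F3)** [BJ, Proposition 3.11] Infinite loop-erased walk from $0$ leaves $B(a)$ within $n$ steps with probability at most $Ce^{-ca^2/n}$.

### Burning

Consider a stable configuration $\zeta$ on a finite graph with sinks. The *threshold* of a site is $\theta(z)=\deg z-\zeta(z)$. Initially only the sinks are burnt. At each step, *use* a previously unused edge from a burnt vertex to an unburnt site $z$. If it is the $\theta(z)$-th edge used into $z$, then $z$ burns and the edge is added to a forest.

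**(S1)** [Dh, MD] A stable configuration is recurrent if and only if every site burns. The stationary measure is uniform on recurrent configurations, and these are as numerous as spanning forests rooted at the sinks. Adding prescribed grains and stabilizing permutes them. If one grain is added along each edge in a set of sink edges, every site topples at most once. The sites that topple are those that can be burnt without using any other sink edge.

**(S2)** Suppose that the next edge is chosen by a deterministic rule depending only on the history of the burning. Then a uniform recurrent configuration produces a uniform forest.

Indeed, the forest determines the history step by step, and hence the thresholds. So the map is injective, and it is bijective by counting. Such variants of the burning bijection appear in [CL, JW].

### Waves

Topple $0$ once, stabilize all other sites, and repeat while $0$ is unstable. The sets $W_1,\dots,W_N$ toppled in these rounds are the *waves*. They satisfy $u=\sum_k\mathbf 1_{W_k}$.

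Let $\pi_V$ be the uniform recurrent measure on $V\setminus\{0\}$, with both $0$ and the wired boundary as sinks. Let $W(\zeta)$ consist of $0$ and the sites that can be burnt without using boundary edges. If $\zeta_k$ is the configuration off $0$ just before wave $k$, then $W_k=W(\zeta_k)$.

**(S3)** [IKP, JR, BHJ] For every function $\Psi$,
$$\mathbb E_{\nu_V}\sum_{k\le N}\Psi(\zeta_k)=g_V(0,0)\,\mathbb E_{\pi_V}\Psi,$$
where $g_V\le g$ is the Green function killed outside $V$.

If we burn from $0$ first, then $W(\zeta)$ is the vertex set of the tree $\mathfrak T_V$ of $0$ in a uniform $0$-wired forest. The laws of $\mathfrak T_V$ and of $(W_1,\dots,W_N)$ converge in total variation as $V\uparrow\mathbb Z^d$. This holds because the limiting objects are finite and each of their values is a cylinder event.

## 3. Proof of Theorem 2

Let $\mathfrak S$ be $\mathfrak T$ or $\mathfrak P$, and write $\mu_r=\mu_r[\mathfrak S]$. Test functions are continuous, nonnegative and compactly supported.

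**Lemma 3.1.** *(a) For $s\ge1$ and all $y$, $\mathbb E|\mathfrak S\cap B(y,s)|^k\le k!\,C^ks^{4k-2}$. Consequently*
$$\mathbb P(|\mathfrak S\cap B(y,s)|>\lambda s^4)\le Ce^{-c\lambda}.\tag{3.1}$$
*The same bounds hold for $\mathfrak T_V$.*

*(b) $r^2\,\mathbb E\prod_{i\le k}\mu_r(f_i)\to c_{\mathfrak S}\,\mathbb N\prod_{i\le k}Y(f_i)$ for every $k\ge1$.*

*Proof.* Let $\Gamma_0=\{0\}$ for $\mathfrak T$, and let $\Gamma_0$ be the infinite path of $0$ for $\mathfrak P$. Run Wilson's algorithm from $x_1,\dots,x_k$, producing $\Gamma_1\subset\dots\subset\Gamma_k$. All the $x_i$ lie in $\mathfrak S$ exactly when each walk stops at $0$ or on an earlier added branch. We identify a vertex of an added branch with its retained time.

Reverse the walks and sum over their endpoints. This gives
$$\mathbb E\prod_i\sum_{x\in\mathfrak S}f_i(x/r)=\sum_{\mathbf t}\mathbb E\Big[\prod_if_i(\omega^i_{n_i}/r);\ \mathcal A_{\mathbf t}\Big].\tag{3.2}$$
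Here $\mathbf t$ is a tree built by successively attaching segments of lengths $n_1,\dots,n_k\ge0$ to existing vertices. The walk $\omega$ is indexed by $\mathbf t$, and $\omega^i$ is its restriction to segment $i$. The event $\mathcal A_{\mathbf t}$ requires that:

- each attachment vertex is the root, or is retained when its segment is traversed towards the root;
- $\omega^i[1,n_i]$ avoids $\Gamma_{i-1}$ for each $i$.

Such a tree is encoded injectively by a shape and $2k-1$ nonnegative integer lengths. Every choice of positive lengths occurs exactly once.

Put $\varphi(x)=(1+|x-y|/s)^{-5/2}$. Summing the Green function bound gives $G\varphi^2\le Cs^2\varphi^{11/10}$. Drop $\mathcal A_{\mathbf t}$, bound each leaf function $\mathbf 1_{B(y,s)}$ by $32\varphi^2$, and sum from the leaves to the root. Each edge contributes a factor $Cs^2$. This proves (a), also in a box.

The part of $G\varphi^2$ coming from times larger than $Ts^2$ is at most $o_T(1)s^2$, uniformly in space, as $T\to\infty$. Interpolating with the previous bound shows that it is at most $o_T(1)s^2\varphi$. So trees with an edge longer than $Tr^2$ contribute $o_T(1)r^{4k-2}$ to (3.2). By bounded convergence, it remains to find the limit of a summand when the lengths divided by $r^2$ have positive limits.

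There are $O_k(m)$ pairs at tree distance $m$ with one point on segment $i$ and the other on an earlier segment. For $\mathfrak P$, count the walk generating $\Gamma_0$ as an earlier segment. The probability that some such pair at distance at least $m$ occupies a single site is therefore $O_k(m^{2-d/2})$.

Now extend a parent walk to a two-sided walk. With probability tending to one, it has cut times on both sides of the attachment vertex, farther than $m$ from that vertex and inside the original segment. Between these times the two loop-erasures agree.

Hence, up to vanishing probability, the condition at each of the $k-1$ branch points is the event defining $\chi$. The condition at the root likewise becomes an event of probability $c_{\mathfrak S}$. Each of these events can be approximated by one depending on boundedly many increments near its vertex. They are therefore asymptotically independent of each other and of the rescaled leaf positions.

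The summand thus tends to $c_{\mathfrak S}\chi^{k-1}\mathbb E\prod_if_i(\xi_i)$. Comparing with (2.3) proves (b). ∎

Fix a test function $f$. By Lemma 3.1, $r^2\mathbb E[\mu_r(f)e^{-\lambda\mu_r(h)}]$ converges to $c_{\mathfrak S}\mathbb N[Y(f)e^{-\lambda Y(h)}]$ for small $\lambda$. These functions are uniformly bounded and analytic on $\operatorname{Re}\lambda>0$, so the convergence extends to all $\lambda\ge0$. Thus
$$r^2\mu(f)\,\mathbb P(\mu_r\in d\mu)\ \Longrightarrow\ c_{\mathfrak S}\,\mu(f)\,\mathbb N(Y\in d\mu)\tag{3.3}$$
as finite measures on the space of Radon measures with the vague topology.

Next we show that the tree does not visit a ball without leaving mass nearby.

**Lemma 3.2.** *Let $0<\varepsilon<|z|/20$, and let $f\ge1$ on $B(z,2\varepsilon)$. Then*
$$\lim_{\lambda\to\infty}\limsup_{r\to\infty}r^2\,\mathbb E\big[e^{-\lambda\mu_r(f)};\ \mathfrak S\cap B(rz,\varepsilon r)\ne\emptyset\big]=0.$$

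*Proof.* We first show that for $1\le a\le|y|/5$ and $|y|$ large,
$$\mathbb P(y\in\mathfrak S,\text{ the path of }y\text{ leaves }B(y,a)\text{ within }n\text{ steps})\le C|y|^{2-d}e^{-ca^2/n}.\tag{3.4}$$
The path of $y$ begins with $\gamma$ with probability at most $\mathrm{wt}(\gamma):=\sum_t\mathbb P_y(\mathrm{LE}(S[0,t])=\gamma)$. Fix an initial piece $\gamma'$ ending at its first exit from $B(y,a)$. The total weight of its extensions to $0$ is $\mathrm{wt}(\gamma')$ times the expected number of visits to $0$ by a walk from its tip before returning to $\gamma'$.

That expectation is at most $C|y|^{2-d}$ times the probability of never returning. Indeed, both events require leaving $B(y,|y|/2)$, and from there the walk escapes with probability at least $c$. Finally, $\mathrm{wt}(\gamma')$ times the escape probability is the probability that infinite loop-erased walk begins with $\gamma'$. So (F3) gives (3.4).

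Fix a small $\tau>0$. Choose $J$ with $\tau r^2/2<2^J\le\tau r^2$, and put $a_j=\varepsilon r\,2^{(j-J)/4}/10$. Let $\gamma$ be the path of a point of $\mathfrak S\cap B(rz,\varepsilon r)$. Call $j\le J$ *fast* if $\operatorname{diam}\gamma[2^j,2^{j+1}]>a_j$. For large $r$, the index $0$ is not fast.

Let $j$ be the first fast index, or $j=J$ if there is none. Then $\gamma[0,2^j]\subset B(rz,2\varepsilon r)$. The vertices $\gamma(i)$ with $2^{j-1}\le i\le2^j$ have pasts of height at least $2^{j-1}$.

If $j$ is fast, the path of each of these vertices moves more than $a_j/2$ within $2^{j+1}$ steps. By Markov's inequality, (3.4), (F1) and (F2), the probability of the fast case is at most
$$C\sum_{j\le J}4^{-j}r^2e^{-ca_j^2/2^j}\le Cr^{-2}\tau^{-2}\sum_{i\ge0}4^i\exp(-c\varepsilon^22^{i/2}/\tau).\tag{3.5}$$

For the other case, let $K$ contain each site $x$ independently with probability $1-\exp(-\lambda r^{-4}f(x/r))$. Then $\mathbb P(K\cap\mathfrak S=\emptyset\mid\mathfrak S)=e^{-\lambda\mu_r(f)}$. The event $\{y\in\mathfrak S,\ K\cap\mathfrak S=\emptyset\}$ is determined by the paths of $K\cup\{y\}$. On it, the past of $y$ avoids $K$. By (F1) and (F2), this case contributes at most
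$$C4^{-J}\sum_{y\in B(rz,2\varepsilon r)}\mathbb P(y\in\mathfrak S,\ K\cap\mathfrak S=\emptyset)\le C\tau^{-2}\,\mathbb E\big[\mu_r(f)e^{-\lambda\mu_r(f)}\big].$$
By (3.3), $r^2$ times the last expectation tends to $0$ as $r\to\infty$ and then $\lambda\to\infty$. Finally let $\tau\to0$ in (3.5). ∎

*Proof of Theorem 2.* Let $F$ vanish on $\{\operatorname{rad}K\le\delta\}$, and take $f\ge1$ on $B(2\delta)$. Cover the sphere of radius $\delta$ by small balls. Since $\mathfrak S$ is connected, Lemma 3.2 gives
$$\lim_{\lambda\to\infty}\limsup_{r\to\infty}r^2\,\mathbb E\big[e^{-\lambda\mu_r(f)};\ \operatorname{rad}\mathfrak S>\delta r\big]=0.\tag{3.6}$$
Also $Y(f)>0$ almost everywhere. So it suffices to prove convergence under the finite measures $r^2(1-e^{-\lambda\mu_r(f)})\mathbb P$ for fixed $\lambda$.

Under these measures, (3.3) identifies the vague limit of $\mu_r$. By (F1) and (F2), the pair $(\mu_r,K_r[\mathfrak S])$ is tight. Any subsequential limit $(Y,K)$ satisfies $\operatorname{supp}Y\subset K$. Lemma 3.2, applied to a countable basis of open balls, gives $K\subset\operatorname{supp}Y\cup\{0\}$. Hence $K=\mathcal R$. ∎

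## 4. Gates

From now on $d\ge9$. We show that a long lattice path inside $\mathfrak T$ must pass through many sites that are accessible from outside. For large $R$ set
$$\kappa=\frac1{6d},\quad \rho=R^{1-\kappa},\quad \rho'=R^{1-\kappa/3},\quad w=R^\kappa,\quad j=\lfloor R^{\kappa/(10d)}\rfloor.$$
An event holds *with overwhelming probability* (w.o.p.) if it fails with probability $O(R^{-p})$ for every $p$.

Write $\mathfrak T[y,y']$ for the tree path between $y$ and $y'$. A *long contact at $y$* is a pair $y,y'\in\mathfrak T$ with $|y-y'|\le w$ and $\operatorname{diam}\mathfrak T[y,y']\ge\rho$.

**Lemma 4.1.** *For each $k$, with probability $1-O(R^{-k/2})$, the sites of $B(2R)\setminus B(R/4)$ at which there is a long contact can be covered by $k$ balls of radius $3\rho$.*

*Proof.* Otherwise there are $k$ long contacts at sites more than $3\rho$ apart. Mark their $2k$ points and the origin. Any two marked points are joined by a tree path of diameter at least $\rho$.

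We can order the $2k$ points as $y_1,\dots,y_{2k}$ so that the branch from $y_m$ to the subtree $\Gamma_{m-1}$ spanned by $0,y_1,\dots,y_{m-1}$ has diameter at least $\rho/2$. To see this, consider the subtree spanned by all marked points. Take a deepest vertex that has a child and is either marked or has at least two children. Below it are unbranched paths ending in marked leaves. If it is marked, each of these paths has diameter at least $\rho$. Otherwise, one of any two has diameter at least $\rho/2$. Put the corresponding leaf last and repeat.

By (2.1), w.o.p. every path $\gamma$ starting in $B(3R)$ satisfies $\sum_{y\in\gamma}(R+|y|)^{2-d}\le R^{4-d+\kappa}$.

Fix the ordered points and run Wilson's algorithm. The walk from $y_m$ must leave $B(y_m,\rho/5)$ and then hit $\Gamma_{m-1}$. If the earlier paths satisfy the last bound, this has conditional probability at most
$$C\sum_{y\in\Gamma_{m-1}}(\rho+|y-y_m|)^{2-d}\le C_k(R/\rho)^{d-2}R^{4-d+\kappa}\le C_kR^{4-d+d\kappa}.$$
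There are at most $C_k(R^dw^d)^k$ choices of ordered points. The total is at most $C_kR^{(8-d+3d\kappa)k}\le C_kR^{-k/2}$. ∎

The next lemma concerns a uniform wired forest of $\mathbb Z^d$ or of a box. Extra roots and deleted vertices are allowed inside a finite set $Z$, provided that the walk moves as simple random walk at all sites outside $Z$.

**Lemma 4.2.** *Let $a_1,\dots,a_m$ be at mutual distances at least $m^3$. Suppose that simple random walk from each $a_i$ avoids $Z$ with probability at least $q>0$. If $m\ge m_0(q)$, there is a set of indices, determined by the stacks outside $Z$, whose size dominates $\mathrm{Bin}(m,q/2)$. The paths of the corresponding $a_i$ avoid $Z$ and are disjoint off the wired boundary.*

*Proof.* Run walks from $a_1,a_2,\dots$ in turn, reading the stacks. Abandon walk $i$ as soon as either of the following happens.

- It arrives in $Z$, or at a site whose stack an earlier walk has read.
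- Its accumulated sum $\sum_tG(a_{i'},S_t)$ exceeds $q/(4m)$ for some $i'\ne i$.

Do not read the stack at the final step.

Given the earlier walks, walk $i$ meets a previously read site with probability at most $m\cdot q/(4m)=q/4$. Since $G^{*2}(a_i,a_{i'})\le Cm^{-3}$, Markov's inequality bounds the probability of the second event by $Cm^{-1}/q\le q/4$. So with conditional probability at least $q/2$, the walk is never abandoned. In that case its loop-erasure is the path of $a_i$, as one sees by starting Wilson's algorithm at $a_i$. ∎

Let $2q>0$ be the probability that simple random walk from $3e_2$ never visits $\mathbb Z\times[-2,2]^{d-1}$. Put $\ell_z=z+\mathbb Ze_1$ and
$$\Phi_z(E)=\sum_{y\in E\setminus\ell_z}\langle y-z\rangle^{2-d}.$$
Fix $\delta_0\in(0,1)$ so small that $\Phi_z(E)\le\delta_0$ has two consequences. First, $E\setminus\ell_z$ avoids $z+[-4,4]^d$. Second, a walk from $z+3e_2$ comes within distance $1$ of $E\setminus\ell_z$ with probability at most $q/2$.

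Call $z\in\mathfrak T$ a *gate* if:

- **(G1)** $\Phi_z(\mathfrak T)\le\delta_0$;
- **(G2)** there are no lattice neighbours $y,y'\in\mathfrak T\setminus\{z\}$ such that $\mathfrak T[y,y']$ contains $z$ and has diameter less than $\rho$.

**Lemma 4.3.** *There is $c>0$ such that the following holds w.o.p. Let $x\in\mathfrak T$ satisfy $R/2\le|x|\le R$, and suppose there is no long contact at any site of $B(x,\rho')$. Then, before leaving $B(x,\rho')$, the path of $x$ contains at least $cj$ gates at mutual distances at least $j^3$.*

*Proof.* By a union bound we may fix $x$. By (3.1), w.o.p. $|\mathfrak T\cap B(z,s)|\le s^5$ for all $z\in B(2R)$ and all dyadic $s\ge w$. On this event,
$$\sum_{y\in\mathfrak T,\ |y-z|>w}\langle y-z\rangle^{2-d}\le Cw^{7-d}\le1/w\qquad(z\in B(2R)).\tag{4.1}$$

We will choose a small constant $b\le\delta_0/2$ and then a large constant $L$. Put $J_z=z+[-L,L]e_1$ and $Q_z=z+[-L,L]\times[-2,2]^{d-1}$.

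Let $\gamma$ be the path of $x$. A *block with centre $z$* is a subpath of $\gamma$ made of consecutive pieces $\gamma^-,J_z,\gamma^+$. We require that both $\gamma^\pm$ avoid $Q_z$, that both leave $B(z,\rho)$, and that
$$\sum_{y\in\gamma^-,\,y'\in\gamma^+}\langle y-y'\rangle^{4-d}+\sum_{y\in\gamma^-\cup\gamma^+}\langle y-z\rangle^{4-d}\le b.\tag{4.2}$$

*Step 1: finding blocks.* We claim that w.o.p., if $x\in\mathfrak T$, then before leaving $B(x,\rho')$ the path $\gamma$ contains $j$ disjoint blocks with centres at least $j^3$ apart.

Let $S$ be the walk generating $\gamma$, continued forever, and let $n=\lceil R^{2-3\kappa/2}\rceil$. Consider times $t\in\{3n,6n,\dots\}$ with $t\le R^{2-\kappa}$. Writing $z=S_t$, call $t$ *good* if:

- every step in $[t-2L,t+2L]$ equals $e_1$;
- $S_s\notin Q_z$ for $L<|s-t|\le n$;
- $S_s\notin B(z,\rho)$ for $n/2\le|s-t|\le n$;
- (4.2) holds for $S[t-n,t-L-1]$ and $S[t+L+1,t+n]$.

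Condition on the first requirement. The second then fails with probability $O(L^{3-d})$. The third fails with probability $o(1)$, because $n\gg\rho^2$. The sum in the fourth has mean $O(L^{8-d})$, by the estimate on $G^{*4}$.

So for $L=L(b)$ large, the times $t$ are good independently with probability at least $\frac12(2d)^{-4L}$. W.o.p. there are at least $cR^{\kappa/2}$ good times, and $S$ stays in $B(x,\rho')$ until time $2R^{2-\kappa}$.

Let $\mathcal L$ be the event that the loop erased at each of the first $R^2$ vertices of $\gamma$ has fewer than $n/3$ steps. Given a finite $\gamma$, the loop at a vertex equals a specified loop of length $m$ with probability at most $(2d)^{-m}$. Hence
$$\mathbb P(\mathcal L^c\mid\gamma)\le CR^2n^{1-d/2}\le1/2.$$
The claim concerns only $\gamma$, so it suffices to prove it on $\mathcal L$.

Let $t$ be good. For $t-L-1\le s\le t+L$, the sets $S[t-n,s]$ and $S[s+1,t+n]$ are disjoint, since $b<1$. On $\mathcal L$ these times $s$ are therefore retained. There is also a retained time in each of $[t-n,t-n/2]$ and $[t+n/2,t+n]$. So the retained times in $[t-n,t+n]$ form a block. The centres are distinct and $j^{3d+1}=o(R^{\kappa/2})$, so a greedy selection proves the claim.

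*Step 2: clearing the surroundings.* Condition on $\gamma$, ending at $0$ and containing such blocks. Call their centres $z_1,\dots,z_j$. We may assume that for every $i$,
$$\sum_{y\in\gamma\setminus\text{block }i}\langle y-z_i\rangle^{2-d}\le1/w.\tag{4.3}$$
Otherwise (4.1) fails or there is a long contact at $z_i$.

The rest of the forest is rooted at $\gamma$ and infinity. The *sleeves* $P_i=Q_{z_i}\setminus J_{z_i}$ are connected, and they are disjoint from each other and from $\gamma$. Let $Z=\gamma\cup\bigcup_iP_i$. By (4.2) and (4.3), $\Phi_{z_i}(Z\setminus Q_{z_i})\le\delta_0$ for large $R$. So Lemma 4.2 applies to the points $a_i=z_i+3e_2$.

Independently of the stacks outside $Z$, the top arrows in each $P_i$ all lead to $a_i$ with probability at least $(2d)^{-|P_i|}$. If this happens for an index supplied by Lemma 4.2, then $P_i\cap\mathfrak T=\emptyset$. Hence, for some $c>0$, w.o.p. at least $3cj$ sleeves avoid $\mathfrak T$.

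Let $\Gamma$ be the union of $\gamma$ and the paths of all sleeve vertices. Call block $i$ *clean* if $P_i\cap\mathfrak T=\emptyset$ and no branch of $\Gamma$ joins $\gamma$ in block $i$.

Generate $\Gamma$ from independent walks. By (4.3), a walk from $P_i$ ever visits $\gamma$ outside block $i$ with probability $O(1/w)$. So w.o.p. at most $cj$ of these $O(j)$ walks do so. If $P_i$ avoids $\mathfrak T$ but block $i$ is not clean, then a walk from another sleeve has stopped on block $i$. Thus w.o.p. there are at least $2cj$ clean blocks.

*Step 3: controlling the side trees.* Condition on $\Gamma$. For a clean block, let $T_i^\pm$ be the set of vertices whose paths first meet $\gamma$ in $\gamma_i^\pm$. Say that the block *fails* if $T_i^-$ is adjacent to $T_i^+$, or if $\Phi_{z_i}(T_i^-\cup T_i^+)>\delta_0/2$.

Take distinct pieces $\sigma_h$ among the $\gamma_i^\pm$ of clean blocks, and arbitrary vertices $y_h$. The probability that each $y_h$ joins $\gamma$ in $\sigma_h$ is at most $\prod_h\sum_{y\in\sigma_h}G(y_h,y)$. Indeed, nothing has yet been attached to $\sigma_h$ when the walk from $y_h$ is run, so that walk must hit $\sigma_h$ itself.

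Sum over the $y_h$, and apply Markov's inequality and (4.2). Any $m$ specified clean blocks all fail with probability at most $(Cb/\delta_0)^m$, where $C$ does not depend on $L$. Choose $b$ so that $Cb/\delta_0\le1/16$. Among $m$ clean blocks, at least half then fail with probability at most $2^m16^{-m/2}=2^{-m}$. So w.o.p. at least $cj$ clean blocks do not fail.

Let $z$ be the centre of such a block. Every $y$ with $\operatorname{diam}\mathfrak T[z,y]<\rho$ lies in $J_z\cup T_i^-\cup T_i^+$. Since there is no long contact at $z$, this includes all points of $\mathfrak T$ within distance $w$ of $z$. Together with (4.1), this gives (G1).

The only lattice neighbours in $\mathfrak T$ of a vertex of $J_z$ are its neighbours along $\gamma$. A pair violating (G2) would therefore join $T_i^-$ to $T_i^+$, which is excluded. Thus $z$ is a gate. ∎

## 5. Double topplings

**Lemma 5.1.** *Uniformly in $V$, $\nu_V(N\ge n)\le Ce^{-c\sqrt n}$.*

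*Proof.* Extend $u$ by zero outside $V$. Counting grains gives $\sum_{y\sim z}(u(y)-u(z))\ge-2d$ at every site. Hence $\mathbb E_0u(S_t)\ge N-t$, where the expectation is over the walk.

Suppose $N\ge n$ and take $t=\lfloor n/2\rfloor$. Then some wave satisfies $\mathbb P_0(S_t\in W_k)\ge1/2$. That wave has at least $ct^{d/2}$ sites in $B(2\sqrt t)$. Now apply (S3) and (3.1). ∎

The lemma passes to infinite volume. By uniform integrability, so does (S3), in the form
$$\mathbb E_\nu\sum_{k\le N}\Psi(W_k)=g(0,0)\,\mathbb E\Psi(\mathfrak T).\tag{5.1}$$

Let $M=\lfloor\sqrt j\rfloor$. Give the boundary edges of $V$ independent uniform labels in $\{1,\dots,M\}$. Let $A_i(\zeta)\subset V\setminus\{0\}$ be the set of sites that can be burnt when the only sink edges allowed are the boundary edges labelled $i$.

**Lemma 5.2.** *Let $\zeta$ have law $\pi_V$. There are configurations $\zeta^1,\dots,\zeta^M$, each of law $\pi_V$ given the labels, with the following property. If $M$ grains are added to $\zeta$ at each neighbour of $0$, then the number of topplings at each site is at most*
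$$1+\sum_{i=1}^M\mathbf 1_{W(\zeta^i)\setminus A_i(\zeta^i)}.$$

*Proof.* Let $\alpha$ place one grain at each neighbour of $0$. Let $\beta_i$ add one grain along each boundary edge labelled $i$, and put $\beta=\sum_i\beta_i$. Write $v(\sigma)$ for the toppling numbers on $V\setminus\{0\}$ when $\zeta+\sigma$ is stabilized. Set
$$\sigma_i=(M-i)\alpha+\beta_1+\dots+\beta_{i-1},$$
and let $\zeta^i$ be the stabilization of $\zeta+\sigma_i$. It has law $\pi_V$ by (S1). By (S1) and the Abelian property,
$$v(\sigma_i+\alpha)-v(\sigma_i+\beta_i)=\mathbf 1_{W(\zeta^i)}-\mathbf 1_{A_i(\zeta^i)}.$$
Since $\sigma_i+\beta_i=\sigma_{i+1}+\alpha$, the left sides sum to $v(M\alpha)-v(\beta)$. Finally, $v(\beta)\le1$ by (S1). ∎

**Proposition 5.3.** *Let $\zeta$ have law $\pi_V$, independently of the labels, and write $W=W(\zeta)$ and $A=A_1(\zeta)$. For every $p$,*
$$\limsup_{V\uparrow\mathbb Z^d}\mathbb P(\operatorname{rad}(W\setminus A)>R)=O(R^{-p}).$$

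*Proof.* Burn from $0$ first, by a rule that ignores the labels. The resulting tree $\mathfrak T_V$ is determined by $W$ and the heights on $W$. By convergence in total variation, Lemmas 4.1 and 4.3 apply to it as $V\uparrow\mathbb Z^d$. We may also assume that it is far from the boundary.

Condition on $W$ and the heights on it. Let $\mathcal G$ be the wired box with $W$ deleted. That no site outside $W$ burns from $0$ means exactly that the outside heights are stable for $\mathcal G$. That all sites then burn from the boundary means exactly that these heights are recurrent for $\mathcal G$. So the outside heights are uniform recurrent on $\mathcal G$.

*Claim.* Let $z_1,\dots,z_m$ be nonzero gates at mutual distances at least $j^3$, with $cj\le m\le j$. Then some $z_i$ lies in $A$, except with conditional probability at most $e^{-c'\sqrt j}$.

To prove this, put $C_i=z_i+[-2,2]^d$ and $a_i=z_i+3e_2$. Let $Z$ consist of $W$, its neighbours and the cubes $C_i$. Let $A'$ be the set that can be burnt from the edges labelled $1$ without entering $Z$. Outside $Z$, thresholds in $\mathcal G$ equal the original thresholds, so $A'\subset A$. The set $A'$ depends only on the labels and the heights outside $Z$.

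Apply (S2) in $\mathcal G$. In a first phase, use all available edges into sites outside $Z$, except boundary edges with labels other than $1$. This phase burns $A'$. Then finish the burning in a fixed order. The resulting tree is uniform for every labelling, so it is independent of the labels. If the path of $a_i$ avoids $Z$ and ends in an edge labelled $1$, then $a_i\in A'$, by induction along the path.

By (G1), simple random walk from $a_i$ avoids $Z$ with probability at least $q$. Disjoint paths end in different boundary edges. By Lemma 4.2, the number of $i$ with $a_i\in A'$ therefore dominates $\mathrm{Bin}(m,q/(2M))$.

Call $C_i$ *loaded* if every site of $C_i\setminus W$ has its largest stable height in $\mathcal G$. Raising heights within the stable range preserves recurrence. So, given all heights outside $C_i$, the cube is loaded with probability at least $(2d)^{-5^d}$. Hence, except with probability $(1-c'/M)^m$, some loaded cube has $a_i\in A'$.

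For such a cube, burning spreads to the gate in three steps.

1. The sites of $C_i$ at graph distance at least $2$ from $\ell_{z_i}$ have no neighbour in $W$, so they have threshold $1$. They form a connected set adjacent to $a_i$, and so lie in $A$.
2. Each of $z_i\pm e_2$ has exactly one neighbour in $W$, so its original threshold is $2$. It has at least two neighbours among the sites of step 1, and so lies in $A$.
3. The site $z_i$ burns from $0$ and has at most two neighbours in $W$. Its threshold is therefore at most $2$, and $z_i\in A$.

This proves the claim.

For each $x$ covered by Lemma 4.3, choose a family of between $cj$ and $j$ gates as in that lemma, as a function of the tree. By the claim and a union bound, w.o.p. every family meets $A$. Fix $k\ge2p$ and assume also the conclusion of Lemma 4.1. We show that $\operatorname{rad}(W\setminus A)\le R$.

The set $W\setminus A$ is connected and contains $0$. Indeed, let $z\in W\setminus\{0\}$. If all the neighbours that caused $z$ to burn from $0$ lay in $A$, then $z$ would lie in $A$. So each nonzero site of $W\setminus A$ has a neighbour in $W\setminus A$ that burnt earlier.

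Divide $B(R)\setminus B(R/2)$ into $3k$ shells of equal width. For large $R$, there is a shell with no long contact at any of its sites. Suppose that $\operatorname{rad}(W\setminus A)>R$. Then $W\setminus A$ contains a lattice path $\lambda$ inside the middle third of this shell, with endpoints $x,x'$ at least $R/(20k)$ apart.

The paths of $x$ and $x'$ merge at distance more than $\rho'$ from one of them, say from $x$. So $\mathfrak T_V[x,x']$ contains every gate in the family of $x$. Each such gate lies on $\mathfrak T_V[y,y']$ for some consecutive sites $y,y'$ of $\lambda$. This pair is not a long contact, so (G2) forces the gate to be $y$ or $y'$. The whole family therefore lies in $W\setminus A$, a contradiction. ∎

*Proof of Theorem 1(a).* Work first in a box. Off the origin, $u$ counts the topplings caused by adding $N$ grains to $\zeta_1$ at each neighbour of $0$. If $N\le M$, Lemma 5.2 bounds these toppling numbers. By (S3),
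$$\nu_V(\operatorname{rad}\mathcal D>R)\le\nu_V(N>M)+g(0,0)\,M\,\mathbb P(\operatorname{rad}(W\setminus A)>R).$$
Let $V\uparrow\mathbb Z^d$. Since $M$ is of the order of a positive power of $R$, Lemma 5.1 and Proposition 5.3 give the first assertion.

By (5.1), $\mathbb E u(x)=g(0,x)$. Therefore
$$0\le g(0,x)-\nu(x\in\mathrm{Av})=\mathbb E(u(x)-1)_+\le\mathbb E[N;\,x\in\mathcal D].$$
The Cauchy–Schwarz inequality finishes the proof. ∎

## 6. One large wave

Put $K_0=B(r^{1/d^2})$ and $K=B(r^{1/d^2}+1)$, so that $|K|\le Cr^{1/d}$. Let $\mathcal E=\{\mathcal D\subset K_0,\ N\le r\}$. By Theorem 1(a) and Lemma 5.1,
$$\mathbb E[N;\,\mathcal E^c]=o(r^{-2}).\tag{6.1}$$
Call a set *large* if its radius exceeds $r^{1/d}$. Let $\mathcal B$ be the event that $\mathcal E$ holds and at least two waves are large.

**Lemma 6.1.** *For $|x|>r^{1/d}$, we have $\nu(\mathcal B,\ x\in\mathrm{Av})\le Cr^{-1/d}G(0,x)$.*

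*Proof.* Work in a box. On this event, $x$ lies in one wave and a different wave is large. Let $m$ be the later of their two indices. Put $H'=W_1\cup\dots\cup W_{m-1}$ and $H=H'\setminus K$. Burn $\zeta_m$ in three phases.

1. Burn as far as possible from $0$. This burns $W_m$.
2. Burn as far as possible using edges from the boundary and from burnt sites outside $K$.
3. Finish the burning.

Before wave $m$, a site $z\in H$ has toppled exactly once, and each of its neighbours has toppled at most once. So $\zeta_m(z)$ is smaller than the number of its neighbours in $H'$. Thus $z$ cannot burn until an edge from $H'$ into $z$ has been used.

The neighbours of $z$ in $H'$ lie outside $K_0$, so they are not in $W_m$. The first site of $H$ to burn therefore needs an edge from $K\setminus W_m$. Consequently all of $H$ burns in phase 3. Every site burnt in phase 3 has a path passing through $K\setminus W_m$.

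So the forest produced by this rule satisfies one of the following:

- $x\in\mathfrak T_V$, and some $y\in K\setminus\mathfrak T_V$ has a large past;
- $\mathfrak T_V$ is large, and $x$ lies in the past of some $y\in K\setminus\mathfrak T_V$.

The rule depends only on the history of the burning. By (S2) and (S3), it suffices to bound these two events for a uniform $0$-wired forest.

Fix $y$, condition on the paths of $x$ and $y$, and apply (F2). Then let $V\uparrow\mathbb Z^d$ and apply (F1). For this $y$, each event has limiting probability at most $CG(0,x)r^{-2/d}$. Summing over $y\in K$ proves the lemma. ∎

*Proof of Theorem 1(b).* It suffices to treat bounded Lipschitz $F$ vanishing on sets of radius at most $\delta$. Write $F_r(v)=F(\mu_r[v],K_r[v])$. Since $g(0,0)c_{\mathfrak T}=1/(2d)$, Theorem 2 and (5.1) give
$$r^2\,\mathbb E\sum_kF_r(W_k)\longrightarrow\frac1{2d}\,\mathbb NF(Y,\mathcal R).\tag{6.2}$$

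Take a test function $f\ge1$ on $B(2\delta)$. On $\mathcal B$, each site outside $K_0$ lies in at most one wave. So Lemma 6.1 gives
$$\mathbb E\Big[\sum_k\mu_r[W_k](f);\ \mathcal B\Big]\le Cr^{-3}+Cr^{-2-1/d}=o(r^{-2}).$$
Apply $1\le e^{-\lambda a}+\lambda a$ with $a=\mu_r[W_k](f)$. By (5.1) and (3.6), letting $r\to\infty$ and then $\lambda\to\infty$, we obtain
$$\mathbb E\big[\#\{k:\operatorname{rad}W_k>\delta r\};\ \mathcal B\big]=o(r^{-2}).$$
Together with (6.1), this lets us discard $\mathcal B\cup\mathcal E^c$ from (6.2), from $\mathbb EF_r(u)$ and from $\mathbb EF_r(\mathrm{Av})$.

On $\mathcal E\setminus\mathcal B$, all these functionals vanish unless $\operatorname{rad}\mathrm{Av}>\delta r$. That event has probability $O(r^{-2})$, by (5.1) and (F1). When it occurs there is exactly one large wave $W$. The other waves lie in $B(r^{1/d})$ and contain at most $Cr^2$ topplings in total. Thus $F_r(u)$ and $F_r(\mathrm{Av})$ differ from $\sum_kF_r(W_k)=F_r(W)$ by $o(1)$, uniformly. Now (6.2) proves the theorem. ∎

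*Proof of Corollary 3.* By (2.2), the laws of $\operatorname{rad}\mathcal R$ and $Y(\mathbb R^d)$ have no atoms. The radius asymptotics and the conditional limit therefore follow from the portmanteau theorem.

In all four cases $\mathbb Ev(x)\le G(0,x)$. Markov's inequality gives
$$\mathbb P(|v|>r^4,\ \operatorname{rad}v\le\delta r)\le C\delta^2r^{-2}.$$
Apply the portmanteau theorem to $\{|v|>r^4,\ \operatorname{rad}v>\delta r\}$, and then let $\delta\to0$. We get $r^2\,\mathbb P(|v|>r^4)\to c\,\mathbb N(Y(\mathbb R^d)>1)$, which is the stated size asymptotic. ∎
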